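\documentclass{article}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\Inj}{\mathrm{Inj}}
\newcommand{\sys}{\mathrm{sys}}
\newcommand{\Ar}{\mathrm{Ar}}
\newcommand{\ph}{p_t^{\HH}}

\title{Faltings' delta invariant on hyperbolic surfaces of large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the infimum of Faltings' delta invariant over compact Riemann surfaces of genus $g$ is $(2-2\log(2\pi^4))g+\Theta(\log g)$, and that the infimum of the Zhang--Kawazumi invariant is $g+O(\log g)$. For locally convergent hyperbolic surfaces, we give a sharp condition on short geodesics and small eigenvalues under which the normalized delta invariant converges to a constant determined by the limit.
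\end{abstract}

\section{Introduction}

Let $S$ be a compact hyperbolic surface of genus $g\ge2$ and area $A=4\pi(g-1)$. We study two invariants that Arakelov theory attaches to the underlying Riemann surface: \emph{Faltings' delta invariant} $\delta(S)$ and the \emph{Zhang--Kawazumi invariant} $\varphi(S)$. We recall only what we need, and refer to \cite[Section 2]{Wil17} for details.

Write $dx$ for the area form, $\Delta$ for the non-negative Laplacian, $0=\lambda_0<\lambda_1\le\dots$ for its eigenvalues, and $[x]$ for the unit mass at $x$. Let $\omega_1,\dots,\omega_g$ be a basis of holomorphic $1$-forms, orthonormal for $\frac i2\int\omega\wedge\overline{\omega'}$. The Bergman density $b$ is defined by $b\,dx=\frac i2\sum_j\omega_j\wedge\overline{\omega_j}$. The Arakelov Green function is the symmetric kernel satisfying
\[
\Delta_yG_\Ar(x,y)=2\pi\big([x]-b(y)/g\big),\qquad \int_S G_\Ar(x,y)b(y)\,dy=0\,,
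\]
and the Arakelov metric is $\varrho|dz|$, where $\log\varrho(z)=-\lim_{w\to z}(G_\Ar(z,w)+\log|z-w|)$. Faltings \cite{Fal84} introduced $\delta$ through theta functions; it is the archimedean term in his Noether formula. We use its expression by the regularized determinant of the Laplacian of the Arakelov metric, due to Soul\'e \cite{Sou89}, with the constants computed by Wentworth \cite{Wen08}:
\begin{equation}\label{eq:wentworth}
\delta(S)=-6\log\frac{\det\Delta_\Ar}{\Vol_\Ar(S)}+(1-g)c_0+gc_1\,.
\end{equation}
Here $c_0=1-24\zeta'(-1)-6\log2\pi-2\log2$ and $c_1=-8\log2\pi$. The Zhang--Kawazumi invariant \cite{Zha10,Kaw08} is $\varphi(S)=2\iint G_\Ar(x,y)|K(x,y)|^2\,dx\,dy$, where $K(x,y)=\sum_j\omega_j(x)\overline{\omega_j(y)}$ and the norm is scaled so that $|K(x,x)|=b(x)$.

Lower bounds on $\delta$ and $\varphi$ are the archimedean input to height inequalities for curves, including the quantitative Bogomolov and Mordell theorems \cite{YYZ26,Wil26}. Our first result determines, to leading order, how small the two invariants can be. Let $\mathcal M_g$ be the moduli space of surfaces of genus $g$, and set
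\[
\kappa=2-2\log(2\pi^4)=-8.544\ldots
\]

\begin{theorem}\label{thm:min}
\leavevmode
\begin{enumerate}
\item Every $S\in\mathcal M_g$ satisfies $\delta(S)\ge\kappa g+2\log g-6\log\log g-13$.
\item As $g\to\infty$,
\[
\inf_{\mathcal M_g}\delta\le\kappa g+(6+o(1))\log g\,,\qquad \inf_{\mathcal M_g}\varphi\le g+(3+o(1))\log g\,.
\]
\item For every $\eps>0$ there is a $C$ such that for all large $g$, a Weil--Petersson random surface $S\in\mathcal M_g$ satisfies $|\delta(S)-\kappa g|\le C\log g$ and $|\varphi(S)-g|\le C\log g$ with probability at least $1-\eps$.
\end{enumerate}
\end{theorem}

Thus $\inf\delta=\kappa g+\Theta(\log g)$. Wilms \cite{Wil26} recently proved that $\varphi(S)>g-2\log g$ for $g\ge3$. Theorem \ref{thm:min} shows that his bound is asymptotically sharp, and that $\inf\varphi=g+O(\log g)$.

We next ask which surfaces are close to the infimum, and what happens for the others. A sequence $S_k$ \emph{converges locally} (in the sense of Benjamini and Schramm) to a random rooted hyperbolic surface $(S_\infty,x_0)$ with law $\mu$ if $(S_k,x_k)$, with $x_k$ a uniform point, converges to it in distribution. The topology is that of pointed geometric convergence: once the roots are lifted to $0\in\HH$, the uniformizing groups converge in the Chabauty sense, up to conjugation by isometries fixing $0$. For $\eta>0$ put
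\[
L_\eta(S)=\frac1A\sum_{\ell_i\le\eta}\frac1{\ell_i}\,,\qquad
\Lambda_\eta(S)=\frac1A\sum_{0<\lambda_j\le\eta}\frac1{\lambda_j}\,,
\]
where the $\ell_i$ are the lengths of the simple closed geodesics. Following Gross, Lachman and Nachmias \cite{GLN26}, we say that $S_k$ has \emph{uniformly integrable geodesics} if $\lim_{\eta\to0}\limsup_kL_\eta(S_k)=0$. We say that it has \emph{uniformly integrable eigenvalues} if $\lim_{\eta\to0}\limsup_k\Lambda_\eta(S_k)=0$.

Let $p_t^S(x,y)$ be the heat kernel of $S$. We write $\ph(d)$ for the heat kernel of $\HH$ at distance $d$, and $\ph=\ph(0)$. For the limit surface define
\[
D_\mu(t)=\int\big[p_t^{S_\infty}(x_0,x_0)-\ph\big]\,d\mu\,,\qquad
M^\infty(x)=2\pi\int_0^\infty\big[p_t^{S_\infty}(x,x)-\ph\big]\,dt\,.
\]

\begin{theorem}\label{thm:local}
Let $S_k$ be compact hyperbolic surfaces of genus tending to $\infty$ which converge locally to $(S_\infty,x_0)$ with law $\mu$. Set
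\[
\delta_\mu=\frac{\kappa}{4\pi}+\int_0^\infty\Big(2+\frac6t\Big)D_\mu(t)\,dt+\frac1{2\pi}\int|\nabla M^\infty(x_0)|^2\,d\mu\,,
\]
with $\delta_\mu=\infty$ when the first integral diverges.
\begin{enumerate}
\item If $S_k$ has uniformly integrable geodesics and eigenvalues, then $\delta_\mu<\infty$ and
\[
\lim_{k\to\infty}\frac{\delta(S_k)}{\Vol(S_k)}=\delta_\mu\,.
\]
\item In all cases $\liminf_k\delta(S_k)/\Vol(S_k)\ge\delta_\mu$. If $\delta_\mu<\infty$ and either of the two conditions fails, then $\limsup_k\delta(S_k)/\Vol(S_k)>\delta_\mu$.
\end{enumerate}
\end{theorem}

For the hyperbolic plane $\delta_\mu=\kappa/4\pi$. This leads to a characterization of the sequences which asymptotically minimize $\delta$.

\begin{corollary}\label{cor:plane}
Let $S_k$ be any sequence of compact hyperbolic surfaces of genus $g_k\to\infty$. Then $\delta(S_k)/g_k\to\kappa$ if and only if $S_k$ converges locally to $\HH$ and has uniformly integrable geodesics and eigenvalues. In this case $\varphi(S_k)/g_k\to1$.
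\end{corollary}

The same two sums give the size of $\delta$ on every surface. We write $f\lesssim h$ if $f\le Ch$ for an absolute constant $C$, and $f\asymp h$ if also $h\lesssim f$. Subscripts list the parameters on which a constant may depend.

\begin{theorem}\label{thm:size}
For every compact hyperbolic surface $S$,
\[
\delta(S)+11g\ \asymp\ g+\sum_{\ell_i\le1}\frac1{\ell_i}+\sum_{0<\lambda_j\le1}\frac1{\lambda_j}\,.
\]
Consequently $\varphi(S)\lesssim\delta(S)+11g\lesssim g^2\max\{1,1/\sys(S)\}$, where $\sys(S)$ is the systole.
\end{theorem}

The proofs follow the method that \cite{GLN26} uses for $\log\det\Delta$: compare the heat kernel of $S$ with that of $\HH$, and control small and large times separately. For compact $S$ put
\[
D(t)=\int_S\big[p_t^S(x,x)-\ph\big]dx\,,\qquad H(t)=\sum_{j\ge1}e^{-\lambda_jt}\,,\qquad
M(x)=2\pi\int_0^\infty\Big[p_t^S(x,x)-\ph-\frac1A\Big]dt\,.
\]
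Then $D\ge0$, $D(t)-1=H(t)-A\ph$, and $\int_SM=2\pi\int_0^\infty(D(t)-1)\,dt$. We call $M$ the \emph{Robin function}. We start from the identity
\begin{equation}\label{eq:start}
\begin{split}
\delta(S)={}&\kappa(g-1)+6\log A-8\log2\pi-6\gamma_0+6\int_0^1\frac{D(t)}t\,dt+6\int_1^\infty\frac{D(t)-1}t\,dt\\
&+\frac1\pi\int_SM\,dx+\frac{g-1}{2\pi g}\int_S|\nabla M|^2\,dx\,,
\end{split}
\end{equation}
where $\gamma_0$ is Euler's constant. Apart from the value of the additive constant, this is a formula of Jorgenson and Kramer \cite{JK09,JK14}; see Remark \ref{rem:constant}. Its first line is governed by the determinant. The second line has no counterpart in \cite{GLN26}, and its last term is quadratic in the heat kernel. We handle it with two pointwise estimates, neither of which needs a spectral gap.

\begin{lemma}\label{lem:lower}
For every $x\in S$, we have $M(x)\ge-\eps_g$, where $\eps_g=\frac1{g-1}\big(1+\log\frac{g+1}2\big)$.
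\end{lemma}

\begin{lemma}\label{lem:gradient}
Let $W(x)=\coth^2(\Inj(x)/2)$, where $\Inj(x)$ is the injectivity radius. Then for every $x\in S$,
\[
|\nabla M(x)|^2\le9W(x)\qquad\text{and}\qquad\Delta M(x)\le W(x)-1\,.
\]
\end{lemma}

We also rely on three groups of known results. The first consists of heat kernel estimates.

\begin{theorem}[{\cite[Lemma 11; Lemma 4 and its proof; Theorem 5]{GLN26}}]\label{thm:gln}
For compact hyperbolic surfaces the following hold.
\begin{enumerate}
\item[(a)] $p_t^S(x,x)-\ph\lesssim(1+\Inj(x)^{-1})(t^{-1/2}+t^{1/2}e^{64t})$ for all $t>0$.
\item[(b)] $L_{1/4}(S)\lesssim\frac1A\int_0^1\frac{D(t)}t\,dt\lesssim1+L_1(S)$. Along a sequence of surfaces, the functions $D(t)/(tA)$ are uniformly integrable on $(0,1)$ if and only if the sequence has uniformly integrable geodesics.
\item[(c)] $H(t)\lesssim A\sqrt{(1+L_1(S))/t}$ for all $t\ge1$.
\end{enumerate}
\end{theorem}

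The second lets us pass from $\delta$ to $\varphi$.

\begin{theorem}[Wilms]\label{thm:wilms}
For every $S\in\mathcal M_g$,
\[
\varphi(S)-g<\tfrac12\big(\delta(S)-\kappa g\big)
\]
by \cite[Theorem 1.1 and Proposition 2.1]{Wil17}. Moreover $\varphi(S)>0$, and $\varphi(S)>g-2\log g$ for $g\ge3$ by \cite[Theorem 1.1]{Wil26}.
\end{theorem}

The third is used only for items 2 and 3 of Theorem \ref{thm:min}.

\begin{theorem}[\cite{WX22,LW24} and {\cite[Theorem 1.8 with $N=0$]{AM23}}]\label{thm:wp}
Let $S\in\mathcal M_g$ be Weil--Petersson random. Then $\PP(\lambda_1\ge1/8)\to1$ as $g\to\infty$. Further, for fixed $B\ge1$ and $\theta>0$, all large $g$, and every bounded measurable $h$ supported in $[0,B\log g]$,
\[
\EE\sum_\gamma h(\ell_\gamma)=\int_0^\infty h(\ell)\frac{4\sinh^2(\ell/2)}{\ell}\,d\ell+O_{B,\theta}\Big(\frac1g\sup_\ell|h(\ell)|e^{(1+\theta)\ell}\Big)\,,
\]
where the sum is over oriented primitive closed geodesics.
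\end{theorem}

\subsection{Previous work and remarks}

Wilms \cite{Wil17} proved the linear lower bound $\delta>(\kappa-2)g$. Together with \cite{Wil26}, his work gives $\delta>\kappa g-4\log g$ for $g\ge3$. Item 1 of Theorem \ref{thm:min} is proved independently of these results, and it makes the logarithmic term positive. In the other direction, Jorgenson and Kramer \cite{JK09,JK14} obtained $\delta=O(g)$ for covers of a fixed surface with a uniform spectral gap. We know of no earlier upper bound with the correct slope, for either invariant.

Parshin asked for a bound on $\delta$ in terms of basic hyperbolic data. The answer in \cite{JK14} involves $1/\lambda_1$, the supremum of $b$, and the error term in the prime geodesic theorem, and its authors note that it may be far from optimal. Theorem \ref{thm:size} gives an answer which is sharp up to absolute constants. It also lowers the exponent of $g$ from $5$ to $2$ in the bound $\varphi\le10^6g^5\max\{1,1/\sys\}$ of Yu, Yuan and Zhou \cite{YYZ26}, although our constant is not explicit.

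Theorem \ref{thm:local} is modelled on the main theorem of \cite{GLN26}, which builds on work of Naud \cite{Nau23} and Lyons \cite{Lyo05}. The proof of Lemma \ref{lem:lower} is a smearing argument of the kind behind the Faltings--Elkies inequality \cite[Chapter VI]{Lan88}. The proof of Lemma \ref{lem:gradient} adapts the classical area theorem for univalent functions.

\begin{remark}\label{rem:constant}
The additive constant printed in \cite[(2)]{JK14} differs from the one in \eqref{eq:wentworth}. This does not affect the order of magnitude of the bounds there, but here the constant matters, so we derive \eqref{eq:start} from \eqref{eq:wentworth} in Lemma \ref{lem:identity}. Two checks on the normalization are available. In genus one, \eqref{eq:wentworth} is Faltings' formula $\delta=-6\log(\operatorname{Im}\tau\,|\eta(\tau)|^4)-8\log2\pi$. Also, the slope that \eqref{eq:wentworth} produces in \eqref{eq:start} is exactly the slope of the lower bound from Theorem \ref{thm:wilms}, which has a quite different proof.
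\end{remark}

\begin{remark}
The determinant needs no condition on eigenvalues, but $\delta$ does. Take surfaces with systole tending to $\infty$, and let $S_k$ be a cyclic cover of degree $n_k$ of the $k$-th one, dual to a non-separating curve. Then $S_k$ converges to $\HH$ and eventually has no short geodesics, while $\lambda_1(S_k)\lesssim_kn_k^{-2}$. If $n_k$ grows fast enough, Theorem \ref{thm:size} gives $\delta(S_k)/\Vol(S_k)\to\infty$.
\end{remark}

\begin{remark}
We do not determine the coefficient of $\log g$ in either infimum. Up to $o(1)$, our bounds place it in $[2,6]$ for $\delta$, and in $[-2,3]$ for $\varphi$.
\end{remark}

\section{Injectivity radius and Green function bounds}

We will use the bound $\ph\le e^{-t/4}/(4\pi t)$, which follows from $\ph=\frac1{2\pi}\int_0^\infty e^{-t(1/4+s^2)}s\tanh(\pi s)\,ds$. We will also use that $\ph(d)$ is decreasing in $d$ and decays faster than any exponential in $d$.

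By the collar lemma \cite[Theorems 4.1.1 and 4.1.6]{Bus92}, there are at most $3g-3$ simple closed geodesics of length at most $2\sinh^{-1}(1)$. Hence $1+L_\eta\asymp_\eta1+L_1$ for $\eta\le2\sinh^{-1}(1)$. (We used this to state Theorem \ref{thm:gln} in terms of $L_1$.) For $\eta\le1$, a point with $\Inj(x)<\eta/2$ lies in the collar of a geodesic of length $\ell<\eta$. At signed distance $\rho$ from that geodesic, the equidistant curve has length $\ell\cosh\rho$, and $\Inj\asymp\ell\cosh\rho$ \cite[Proposition 10]{GLN26}. So the integral of $\Inj^{-2}$ over the collar is $\lesssim\int_{\mathbb R}(\ell\cosh\rho)^{-1}d\rho\lesssim1/\ell$. Therefore
\begin{equation}\label{eq:W}
\frac1A\int_{\{\Inj<\eta/2\}}W\,dx\lesssim L_\eta(S)\quad(0<\eta\le1)\,,\qquad\frac1A\int_SW\,dx\lesssim1+L_1(S)\,.
\end{equation}

Write $S=\Gamma\backslash\HH$ and $d_\gamma(x)=\mathrm{dist}(\tilde x,\gamma\tilde x)$ for a lift $\tilde x$ of $x$. Then $p_t^S(x,x)-\ph=\sum_{\gamma\ne1}\ph(d_\gamma(x))$. This is at least $\ph(2R)$ when $\Inj(x)\le R$, and so
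\begin{equation}\label{eq:thin}
\Vol\{x:\Inj(x)\le R\}\lesssim_R\int_0^1\frac{D(t)}t\,dt\,.
\end{equation}

The Green function of $\HH$ is $G_\HH(d)=2\pi\int_0^\infty\ph(d)\,dt=-\log\tanh(d/2)$. The Green function of $S$ is $G(x,y)=2\pi\int_0^\infty[p_t^S(x,y)-1/A]\,dt$. It is a positive semidefinite kernel, and satisfies $\Delta_yG=2\pi([x]-1/A)$ and $\int_SG(x,y)\,dy=0$. Subtracting the two integrals gives
\begin{equation}\label{eq:robin}
M(x)=\lim_{y\to x}\big[G(x,y)-G_\HH(\mathrm{dist}(x,y))\big]=-\log2+\lim_{y\to x}\big[G(x,y)+\log\mathrm{dist}(x,y)\big]\,.
\end{equation}

The next lemma is the computation of Jorgenson and Kramer \cite{JK09}, with the constants of \eqref{eq:wentworth}.

\begin{lemma}\label{lem:identity}
The identity \eqref{eq:start} holds, and
\begin{equation}\label{eq:laplacianM}
\Delta M=4\pi b-\frac g{g-1}\,.
\end{equation}
\end{lemma}

\begin{proof}
Put $u(x)=\frac1g\int_SG(x,y)b(y)\,dy$ and $I=\frac1g\int_Sub$. Then
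\[
\int_Su=0\,,\qquad\Delta u=2\pi\Big(\frac bg-\frac1A\Big)\,,\qquad\int_S|\nabla u|^2=2\pi I\,,
\]
and $G_\Ar(x,y)=G(x,y)-u(x)-u(y)+I$. By \eqref{eq:robin}, the Arakelov metric is $e^{2f}$ times the hyperbolic metric, where
\[
f=-\log2-M+2u-I\,.
\]
Its curvature form is $(\Delta f-1)\,dx$. By Arakelov's theorem \cite{Ara74}, this form also equals $-(Ab/g)\,dx$. Thus $\Delta f=-2(g-1)\Delta u$, and so $\Delta M=2g\Delta u$, which is \eqref{eq:laplacianM}. It follows that $\int|\nabla f|^2=8\pi(g-1)^2I$ and $\int|\nabla M|^2=8\pi g^2I$. Polyakov's formula \cite{OPS88} now gives
\begin{align*}
-6\log\frac{\det\Delta_\Ar}{\Vol_\Ar(S)}+6\log\frac{\det\Delta}A
&=\frac1{2\pi}\int_S\big(|\nabla f|^2-2f\big)\\
&=4(g-1)^2I+4(g-1)(\log2+I)+\frac1\pi\int_SM\\
&=4(g-1)\log2+\frac1\pi\int_SM+\frac{g-1}{2\pi g}\int_S|\nabla M|^2\,.
\end{align*}
For the hyperbolic determinant we have \cite[Section 2]{Nau23}
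\[
\log\det\Delta=E_\HH A+\gamma_0-\int_0^1\frac{D(t)}t\,dt-\int_1^\infty\frac{D(t)-1}t\,dt\,,\qquad 4\pi E_\HH=4\zeta'(-1)-\tfrac12+\log2\pi\,.
\]
Substitute both formulas in \eqref{eq:wentworth}, and write $(1-g)c_0+gc_1=c_1+(g-1)(c_1-c_0)$. The coefficient of $g-1$ is
\[
c_1-c_0-24\pi E_\HH+4\log2=2-8\log\pi-2\log2=\kappa\,.\qedhere
\]
\end{proof}

The function $M$ depends on the whole surface, but its gradient can be approximated by local quantities. On any complete hyperbolic surface and for $0<T\le\infty$, let $M^T(x)=2\pi\int_0^T[p_t^S(x,x)-\ph]\,dt$.

\begin{lemma}\label{lem:truncation}
\leavevmode
\begin{enumerate}
\item For fixed $t,T<\infty$, both $p_t^S(x,x)$ and $|\nabla M^T(x)|$ are continuous functions of the rooted surface $(S,x)$.
\item If $M^\infty(x)<\infty$, then $M^\infty$ is $C^1$ and $\nabla M^T(x)\to\nabla M^\infty(x)$ as $T\to\infty$.
\item If $S$ is compact and $1<T<\infty$, then
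\[
\int_S|\nabla M-\nabla M^T|\,dx\le\frac{4\pi}{\sqrt{T-1}}\int_1^\infty H(t)\,dt\,.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We have $M^T=\sum_{\gamma\ne1}q_T(d_\gamma)$, where $q_T(d)=2\pi\int_0^T\ph(d)\,dt$. On $\HH$ this radial function satisfies $\Delta q_T=2\pi([0]-p_T^\HH)$. Green's formula on a ball of radius $d$ gives $q_T'(d)=-m_T(d)/\sinh d$, where $m_T(d)\le1$ is the mass of $p_T^\HH$ outside that ball. Hence
\begin{equation}\label{eq:gradsum}
\nabla M^T=-\sum_{\gamma\ne1}\frac{m_T(d_\gamma)}{\sinh d_\gamma}\nabla d_\gamma\,,\qquad|\nabla d_\gamma|\le2\,.
\end{equation}
Along a convergent sequence of rooted surfaces, the injectivity radius at the root is bounded below. So the number of $\gamma$ with $d_\gamma\le R$ is $O(e^R)$, uniformly. Since $\ph(d)$ and $m_T(d)$ decay faster than any exponential, the series for $p_t^S(x,x)$ and the series \eqref{eq:gradsum} have uniformly small tails. They converge term by term, which proves item 1.

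For $d$ bounded away from $0$, both $q_\infty(d)=G_\HH(d)$ and $1/\sinh d$ are comparable to $e^{-d}$. So if $M^\infty(x)<\infty$, the series for $M^\infty$ and its termwise gradient converge locally uniformly. As $m_T(d)\to1$ when $T\to\infty$, item 2 follows by dominated convergence in \eqref{eq:gradsum}.

For item 3, let $\psi_j$ be real orthonormal eigenfunctions. Up to an additive constant, $M-M^T$ equals $2\pi\sum_{j\ge1}\lambda_j^{-1}e^{-\lambda_jT}\psi_j^2$. By Cauchy--Schwarz, $\int|\nabla(\psi_j^2)|\le2\sqrt{\lambda_j}$. It remains to note that $\sqrt\lambda\,e^{-\lambda(T-1)}\le(T-1)^{-1/2}$ and $\sum_{j\ge1}\lambda_j^{-1}e^{-\lambda_j}=\int_1^\infty H$.
\end{proof}

\section{Proofs}

\begin{proof}[Proof of Lemma \ref{lem:lower}]
Fix $r\in(0,1)$, and define $R$ by $\tanh(R/2)=r$. The function $k=\max\{G_\HH+\log r,0\}$ is the Dirichlet Green function of a ball of radius $R$. In the disc model, the Euclidean disc of radius $s$ has hyperbolic area $4\pi s^2/(1-s^2)$, so
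\[
\tau:=\frac1A\int_\HH k=\frac1A\int_0^r\frac{4\pi s^2}{1-s^2}\,\frac{ds}s=-\frac{\log(1-r^2)}{2(g-1)}\,.
\]
Let $\sigma$ be the projection to $S$ of the uniform probability measure on the circle of radius $R$ about $\tilde x$. Put
\[
N(y)=\sum_{\gamma\in\Gamma}k(\mathrm{dist}(\tilde x,\gamma\tilde y))\ge0\,,\qquad U(y)=\int G(z,y)\,d\sigma(z)\,.
\]
The function $U$ is continuous, being the potential of arclength on a smooth curve. Both $N$ and $G(x,\cdot)-U$ have Laplacian $2\pi([x]-\sigma)$. Comparing their means, we get
\begin{equation}\label{eq:smear}
G(x,y)-U(y)=N(y)-\tau\,.
\end{equation}
Now $N(y)\ge G_\HH(\mathrm{dist}(x,y))+\log r$. Letting $y\to x$ and using \eqref{eq:robin} gives $M(x)\ge U(x)+\log r-\tau$. On the other hand, integrating \eqref{eq:smear} against $\sigma$ gives
\[
U(x)=\iint G\,d\sigma\,d\sigma+\int N\,d\sigma-\tau\ge-\tau\,,
\]
because $G$ is positive semidefinite. Hence
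\[
M(x)\ge\log r+\frac{\log(1-r^2)}{g-1}\,.
\]
Take $r^2=\frac{g-1}{g+1}$. Then $1-r^2=\frac2{g+1}$ and $\log r=-\frac12\log(1+\frac2{g-1})\ge-\frac1{g-1}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:gradient}]
Let $z$ be the disc coordinate centred at $x$, in which the metric is $2|dz|/(1-|z|^2)$. It is a chart on $|z|<r$, where $r=\tanh(\Inj(x)/2)=W(x)^{-1/2}$.

If a holomorphic form $a(z)\,dz$ has norm $1$ on $S$, then $\pi r^2|a(0)|^2\le1$ by the mean value inequality. Since $b(x)$ is the supremum of $|a(0)|^2/4$ over such forms, $4\pi b(x)\le W(x)$. With \eqref{eq:laplacianM}, this gives the bound on $\Delta M$.

For the gradient, let $h(z,w)=G(z,w)+\log|z-w|$, which is smooth and symmetric in the chart. By \eqref{eq:robin}, $M(z)=h(z,z)-\log(1-|z|^2)$. Let $\partial$ denote differentiation in $\operatorname{Re}z$, and set $a_0=\partial h(z,0)|_{z=0}$. Then $\partial M(0)=2a_0$. The metric at the origin is $2|dz|$, so after rotating the chart we may assume that $|\nabla M(x)|=|a_0|$.

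Consider the dipole potential $v(y)=\partial G(z,y)|_{z=0}$. It has mean zero on $S$. It is harmonic on $S\setminus\{x\}$, because away from the diagonal $\Delta_yG(z,y)=-2\pi/A$ does not depend on $z$. In the chart,
\[
v(w)=a_0+\operatorname{Re}\Big(\frac1w+\sum_{n\ge1}a_nw^n\Big)\,.
\]
For $s<r$, Green's formula on the complement of $\{|w|\le s\}$ gives
\[
0\le\int_{S\setminus\{|w|\le s\}}|\nabla v|^2=-\int_0^{2\pi}v\,s\frac{\partial v}{\partial s}\,d\vartheta=\pi\Big(s^{-2}-\sum_{n\ge1}n|a_n|^2s^{2n}\Big)\,,
\]
where $w=se^{i\vartheta}$. Letting $s\to r$, we find $|a_n|\le r^{-n-1}$. On the circle $|w|=r/2$ we therefore have
\[
|v-a_0|\le\frac2r+\frac1r\sum_{n\ge1}2^{-n}=\frac3r\,.
\]
By the maximum principle, the same bound holds on all of $S$ outside this circle. The integral of $v-a_0$ over the inside of the circle vanishes, by rotational symmetry. Since $\int_Sv=0$, we conclude that $A|a_0|=|\int_S(v-a_0)|\le3A/r$.
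\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:min}]
We begin with item 1. Let $T=4\log g>1$. We use $D-1\ge-1$ on $[1,T]$ and $D-1\ge-A\ph$ on $[T,\infty)$ to get
\[
\int_1^\infty\frac{D(t)-1}t\,dt\ge-\log T-(g-1)\int_T^\infty\frac{e^{-t/4}}{t^2}\,dt\ge-\log T-\frac4{T^2}\ge\gamma_0-\log\log g-2.5\,.
\]
By Lemma \ref{lem:lower}, $\frac1\pi\int M\ge-4-4\log\frac{g+1}2$. We also have $-\kappa+6\log4\pi-8\log2\pi>9.02$. Finally, $6\log(g-1)-4\log\frac{g+1}2-2\log g$ is increasing in $g$, and exceeds $-3.01$ at $g=2$. Inserting these bounds in \eqref{eq:start} and dropping the gradient term yields
\begin{equation}\label{eq:lowerdelta}
\delta(S)\ge\kappa g+2\log g-6\log\log g-13+6\int_0^1\frac{D(t)}t\,dt\,.
\end{equation}
As $D\ge0$, item 1 follows.

For items 2 and 3, let $S$ be Weil--Petersson random. From now on let $T=8\log g$, and put
\[
X=\int_0^TD(t)\,dt\,,\qquad Y=\int_0^T\frac{D(t)}t\,dt\,.
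\]
Fix $\eta\in(0,1)$, and let $\mathcal G$ be the event that $\lambda_1\ge1/8$ and $\sys(S)\ge\eta$. Theorem \ref{thm:wp}, applied with $h=\mathbf 1_{[0,\eta]}$, shows that $\PP(\mathcal G^c)\lesssim\eta^2+o(1)$.

\paragraph{A deterministic bound on $\mathcal G$.}
On $\mathcal G$ we have $L_1\lesssim1/\eta$. By Theorem \ref{thm:gln}(c),
\[
\int_T^\infty H(t)\,dt\le8e^{-(T-1)/8}H(1)\lesssim_\eta1\,.
\]
Since $D-1\le H$, it follows that
\begin{equation}\label{eq:linear}
\int_0^1\frac Dt\,dt+\int_1^\infty\frac{D-1}t\,dt\le Y+O_\eta(1)\,,\qquad\frac1{2\pi}\int_SM\le X-T+O_\eta(1)\,.
\end{equation}
The spectral gap also gives $\int_1^\infty[p_t^S(x,x)-1/A]\,dt\le8p_1^S(x,x)$. Together with Theorem \ref{thm:gln}(a), this shows that $M\le O_\eta(1)$ everywhere.

Let $F=M+\eps_g$. By Lemma \ref{lem:lower} and the last two bounds,
\[
0\le F\le O_\eta(1)\,,\qquad\int_SF\lesssim X+\log g+O_\eta(1)\,.
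\]
Because $F\ge0$, Lemma \ref{lem:gradient} gives
\[
\int_S|\nabla M|^2=\int_SF\,\Delta M\le\int_SF\,(W-1)\,.
\]
Fix $R\ge1$. Where $\Inj>R$ we have $W-1\lesssim e^{-R}$. The rest of $S$ has area $O_R(Y)$ by \eqref{eq:thin}, and there $F(W-1)\lesssim_\eta1$. Combining this with \eqref{eq:start} and \eqref{eq:linear}, we obtain on $\mathcal G$
\begin{equation}\label{eq:upperdelta}
\delta(S)-\kappa g\le6\log g+2(X-T)+Ce^{-R}(X+\log g)+C_{\eta,R}(1+Y)\,,
\end{equation}
where $C$ is an absolute constant.

\paragraph{First moments.}
We claim that
\begin{equation}\label{eq:moments}
\EE[X\mathbf 1_{\mathcal G}]\le T+O_\eta(1)\,,\qquad\EE[Y\mathbf 1_{\mathcal G}]\le\log T+O_\eta(1)\,.
\end{equation}
Let $k_t(u)=(4\pi t)^{-1/2}e^{-t/4-u^2/4t}$. By the Selberg trace formula, $X=\sum_\gamma h_0(\ell_\gamma)$ and $Y=\sum_\gamma h_1(\ell_\gamma)$, summed over oriented primitive closed geodesics, where
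\[
h_i(\ell)=\sum_{n\ge1}\frac{\ell}{2\sinh(n\ell/2)}\int_0^Tk_t(n\ell)\,\frac{dt}{t^i}\,.
\]
For $s\ge1$ and $u>0$ we have the standard integral
\begin{equation}\label{eq:laplace}
\int_0^\infty e^{-s(s-1)t}k_t(u)\Big(1+\frac1t\Big)dt=\Big(\frac1{2s-1}+\frac1u\Big)e^{-(s-1/2)u}\,.
\end{equation}
Taking $s=1$ and $s=2$ shows that for $\ell\ge\eta$, the $n$-th term of $h_i(\ell)$ is
\begin{equation}\label{eq:term}
\lesssim_\eta\ell\min\{e^{-n\ell},\,e^{2T-2n\ell}\}\,.
\end{equation}
Any surface of genus $g$ has $O(ge^u)$ primitive closed geodesics of length at most $u$ \cite[Lemma 6.6.4]{Bus92}. So those longer than $3T$ contribute $O_\eta(gTe^{-T})=o(1)$ to $X$ and $Y$.

On $\mathcal G$ the remaining lengths lie in $[\eta,3T]$. We apply Theorem \ref{thm:wp} to the non-negative functions $h_i\mathbf 1_{[\eta,3T]}$, with $B=24$ and $\theta=1/48$. By \eqref{eq:term}, the error term is $O_\eta(Tg^{-1/2})$, and the terms with $n\ge2$ contribute $O_\eta(1)$ to the main term. For $n=1$ and each $t$,
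\[
\int_0^\infty\frac{4\sinh^2(\ell/2)}\ell\cdot\frac{\ell\,k_t(\ell)}{2\sinh(\ell/2)}\,d\ell\le\int_{\mathbb R}e^{\ell/2}k_t(\ell)\,d\ell=1\,.
\]
Thus $n=1$ contributes at most $T$ to the first expectation, and the times $t\in[1,T]$ contribute at most $\log T$ to the second. By \eqref{eq:laplace} with $s=2$, the times $t\le1$ contribute to the second expectation at most
\[
e^2\int_0^\infty2\sinh(\ell/2)\Big(\frac13+\frac1\ell\Big)e^{-3\ell/2}\,d\ell<\infty\,.
\]
This proves \eqref{eq:moments}.

\paragraph{Conclusion.}
Let $\eps\in(0,1)$, and choose $\eta$ so that $\PP(\mathcal G^c)\le\eps/8$ for large $g$. By \eqref{eq:moments} and Markov's inequality,
\[
\PP\big(\mathcal G,\,Y>\sqrt{\log g}\big)\to0\,,\qquad\PP\big(\mathcal G,\,X>(1+\eps)T\big)\le1-\frac\eps2+o(1)\,.
\]
So for large $g$, some surface in $\mathcal G$ has $Y\le\sqrt{\log g}$ and $X\le(1+\eps)T$. For this surface, \eqref{eq:upperdelta} gives
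\[
\delta(S)-\kappa g\le\big(6+16\eps+17Ce^{-R}+o(1)\big)\log g\,.
\]
Since $\eps$ and $R$ are arbitrary, this is the bound on $\inf\delta$ in item 2. The bound on $\inf\varphi$ follows from Theorem \ref{thm:wilms}.

Similarly, $\PP(\mathcal G,\,X>2T/\eps)\le\eps/2+o(1)$. Hence, for large $g$, \eqref{eq:upperdelta} with $R=1$ gives $\delta(S)-\kappa g\lesssim_\eps\log g$ with probability at least $1-\eps$. The other three inequalities in item 3 follow from this one, item 1 and Theorem \ref{thm:wilms}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:size}]
Define
\[
f_S(t)=\frac1A\Big(2+\frac6t\Big)\cdot\begin{cases}D(t),&t\le1,\\ H(t),&t>1,\end{cases}
\qquad Q(S)=\frac{g-1}{2\pi g}\cdot\frac1A\int_S|\nabla M|^2\,.
\]
Both are non-negative. Since $D-1=H-A\ph$, the identity \eqref{eq:start} reads
\begin{equation}\label{eq:normalized}
\frac{\delta(S)}A=\frac\kappa{4\pi}-\int_1^\infty\Big(2+\frac6t\Big)\ph\,dt+\int_0^\infty f_S(t)\,dt+Q(S)+O\Big(\frac{\log g}g\Big)\,.
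\end{equation}
We have $\int_T^\infty H=\sum_{j\ge1}\lambda_j^{-1}e^{-\lambda_jT}$. So for $T\ge1$ and $\eta>0$,
\begin{equation}\label{eq:tail}
e^{-1}\Lambda_{1/T}(S)\le\frac1A\int_T^\infty H(t)\,dt\le\Lambda_\eta(S)+\frac{e^{-\eta(T-1)}}\eta\cdot\frac{H(1)}A\,.
\end{equation}
Taking $T=\eta=1$ and using Theorem \ref{thm:gln}(b) and (c), we find that $1+\int f_S\asymp1+L_1+\Lambda_1$. By Lemma \ref{lem:gradient} and \eqref{eq:W}, $Q(S)\lesssim1+L_1$. Hence
\[
\delta(S)+Cg\asymp A(1+L_1+\Lambda_1)
\]
for a large enough absolute constant $C$. By Theorem \ref{thm:wilms}, $\delta(S)+11g>2\varphi(S)+0.4g$. This allows us to replace $C$ by $11$, and it also gives $\varphi(S)\lesssim\delta(S)+11g$.

For the last inequality, suppose that $0<\lambda_j\le1$. Theorem \ref{thm:gln}(c) gives
\[
j/e\le H(1/\lambda_j)\lesssim A\sqrt{(1+L_1)\lambda_j}\,.
\]
Thus $1/\lambda_j\lesssim A^2(1+L_1)/j^2$. Now sum over $j$, and use $L_1\lesssim1/\sys(S)$.
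\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
We attach the subscript $k$ to quantities on $S_k$, and let $x_k$ be a uniform point of $S_k$. We first reduce to the case
\begin{equation}\label{eq:bounded}
\sup_k\big(L_1(S_k)+\Lambda_1(S_k)\big)<\infty\,.
\end{equation}
In item 1, $L_1$ is bounded because $1+L_1\asymp_\eta1+L_\eta$. Then $\Lambda_1$ is bounded by \eqref{eq:tail} with $T=1$ and Theorem \ref{thm:gln}(c). For the first assertion of item 2, we may assume that the lower limit is finite and pass to a subsequence attaining it. For the second assertion, we may assume that the upper limit is finite. In both cases Theorem \ref{thm:size} gives \eqref{eq:bounded}. We now treat the two varying terms of \eqref{eq:normalized} in turn.

\paragraph{The linear term.}
Fix $t>0$. By Lemma \ref{lem:truncation}, $p_t^{S_k}(x_k,x_k)$ converges in distribution to $p_t^{S_\infty}(x_0,x_0)$. By Theorem \ref{thm:gln}(a), its square is $\lesssim_tW(x_k)$, so by \eqref{eq:W} and \eqref{eq:bounded} it is bounded in $L^2$. Therefore $D_k(t)/A_k\to D_\mu(t)$, and $f_{S_k}$ converges pointwise to
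\[
f(t)=\Big(2+\frac6t\Big)\big(D_\mu(t)+\ph\mathbf 1_{t>1}\big)\,.
\]
The integrals $\int f_{S_k}$ are bounded, so Fatou's lemma gives
\begin{equation}\label{eq:fatou1}
\int_0^\infty f\le\liminf_{k\to\infty}\int_0^\infty f_{S_k}<\infty\,.
\end{equation}
In particular $\int_0^\infty D_\mu(t)\,dt<\infty$, and so $M^\infty(x_0)<\infty$ almost surely.

The functions $f_{S_k}$ are uniformly bounded on $(1,\infty)$, by Theorem \ref{thm:gln}(c). By the theorems of Vitali and Scheff\'e, $\int f_{S_k}\to\int f$ if and only if the following two conditions both hold: the $f_{S_k}$ are uniformly integrable on $(0,1)$, and $\lim_{T\to\infty}\limsup_k\int_T^\infty f_{S_k}=0$. By Theorem \ref{thm:gln}(b), the first is equivalent to uniformly integrable geodesics. By \eqref{eq:tail}, the second is equivalent to uniformly integrable eigenvalues.

\paragraph{The quadratic term.}
We use the three items of Lemma \ref{lem:truncation}. For fixed $T$, the variable $|\nabla M_k^T(x_k)|$ converges in distribution to $|\nabla M^T(x_0)|$. As $T\to\infty$, the latter converges almost surely to $|\nabla M^\infty(x_0)|$. Finally, by \eqref{eq:tail} and \eqref{eq:bounded},
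\[
\sup_k\EE\big|\nabla M_k(x_k)-\nabla M_k^T(x_k)\big|\to0\qquad\text{as }T\to\infty\,.
\]
These three facts imply that $|\nabla M_k(x_k)|$ converges in distribution to $|\nabla M^\infty(x_0)|$ \cite[Theorem 3.2]{Bil99}. By Fatou's lemma,
\begin{equation}\label{eq:fatou2}
\frac1{2\pi}\int|\nabla M^\infty(x_0)|^2\,d\mu\le\liminf_{k\to\infty}Q(S_k)<\infty\,.
\end{equation}
If $S_k$ has uniformly integrable geodesics, then the variables $W(x_k)$ are uniformly integrable by \eqref{eq:W}. By Lemma \ref{lem:gradient}, so are the variables $|\nabla M_k(x_k)|^2$. In that case $Q(S_k)$ converges to the left-hand side of \eqref{eq:fatou2}.

\paragraph{Conclusion.}
If we replace the two varying terms of \eqref{eq:normalized} by the left-hand sides of \eqref{eq:fatou1} and \eqref{eq:fatou2}, and drop the error term, we get $\delta_\mu$. This proves item 1 and the first assertion of item 2. Now suppose that $\limsup_k\delta(S_k)/A_k\le\delta_\mu<\infty$. Then \eqref{eq:fatou1} and \eqref{eq:fatou2} force $\int f_{S_k}\to\int f$. As shown above, this implies that $S_k$ has uniformly integrable geodesics and eigenvalues.
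\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:plane}]
If $S_\infty=\HH$, then $D_\mu$ and $M^\infty$ vanish, and $\delta_\mu=\kappa/4\pi$. So the stated conditions imply $\delta(S_k)/g_k\to\kappa$, by item 1 of Theorem \ref{thm:local}.

Conversely, suppose that $\delta(S_k)/g_k\to\kappa$. By \eqref{eq:lowerdelta}, $\int_0^1D_k(t)\,dt/t=o(g_k)$. By \eqref{eq:thin}, for each $R$ the proportion of points with $\Inj\le R$ tends to $0$. This is local convergence to $\HH$, and item 2 of Theorem \ref{thm:local} then gives both uniform integrability conditions. Finally, Theorem \ref{thm:wilms} gives, for large $k$,
\[
-2\log g_k<\varphi(S_k)-g_k<\tfrac12\big(\delta(S_k)-\kappa g_k\big)=o(g_k)\,.\qedhere
\]
\end{proof}

\end{document}
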